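# Hamada's conjecture on the p-rank of geometric designs is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamada conjectured in 1973 that the design of points and $d$-flats of a finite affine or projective geometry has the least $p$-rank among all designs with its parameters. We disprove this with simple designs, one of which has only 256 points. Over every finite field and in every sufficiently large dimension $n$, the conjecture fails for all $2\le d\le n-2$ in both geometries, except possibly for $PG_{n-2}(n,2)$. When $d/n$ is bounded away from 0 and 1, it fails by a power of the number of points. The proof builds on the idea behind the lifted codes of Guo, Kopparty and Sudan.

## 1. Introduction

A *design* is a 2-$(v,k,\lambda)$ design. It is *simple* if no block is repeated. Throughout, $q=p^s$ with $p$ prime, and $\operatorname{rk}D$ is the rank of the incidence matrix of $D$ in characteristic $p$. The *geometric designs* $AG_d(n,q)$ and $PG_d(n,q)$ consist of the points and $d$-flats of affine and projective $n$-space over $\mathbb F_q$. Both have $\lambda={n-1\brack d-1}$, a Gaussian coefficient.

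**Hamada's conjecture [5].** *If $D$ has the parameters of a geometric design $G$, then $\operatorname{rk}D\ge \operatorname{rk}G$.*

This is also called the weak form. The strong form adds that equality forces $D\cong G$.

**Previous results.** The conjecture was proved for $PG_{n-1}(n,2)$ and $AG_{n-1}(n,2)$ by Hamada and Ohmori [6], and for $PG_1(n,2)$ and $AG_1(n,3)$ by Doyen, Hubaut and Vandensavel [3]. Teirlinck [11] proved it for $AG_2(n,2)$ among 3-designs.

The strong form is known to fail. Non-geometric designs of *equal* rank were given by Tonchev [12] and by Harada, Lam and Tonchev [7]. Infinite families were given by Jungnickel and Tonchev [8] and by Clark, Jungnickel and Tonchev [2].

The inequality itself has remained open. Barkol, Ishai and Weinreb [1] connected it to locally correctable codes. Kothari and Manohar [10] proved it for 2-$(v,4,1)$ designs up to a constant factor in $v-\operatorname{rk}D$. To my knowledge, no simple design with geometric parameters and smaller rank was known.

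**New results.**

**Theorem 1.** *There is a simple 2-$(256,16,21)$ design of 2-rank at most $112$, whereas $AG_2(4,4)$ has 2-rank $129$. There is a simple 2-$(341,21,21)$ design of 2-rank at most $142$, whereas $PG_2(4,4)$ has 2-rank $146$.*

**Theorem 2.** *For every prime power $q$ there is an $n_0$ such that the following holds. Let $n\ge n_0$ and $2\le d\le n-2$. Let $G$ be $AG_d(n,q)$ or $PG_d(n,q)$, other than $PG_{n-2}(n,2)$. Then some simple design $D$ with the parameters of $G$ has $\operatorname{rk}D<\operatorname{rk}G$.*

**Theorem 3.** *For every $q$ and $\varepsilon>0$ there is an $\eta>0$ such that the following holds for large $n$. Let $\varepsilon n\le d\le(1-\varepsilon)n$, and let $G$ be $AG_d(n,q)$ or $PG_d(n,q)$, with $v$ points. Then some simple design $D$ with the parameters of $G$ has*
$$\operatorname{rk}D\le v^{-\eta}\operatorname{rk}G .$$

**Method.** Guo, Kopparty and Sudan [4] obtain codes of high rate from the following fact. If $m$ and the characteristic are fixed and $Q$ is large, the lines of $\mathbb F_Q^m$ span a space of dimension polynomially smaller than $Q^m$. The reason is that the monomials involved must avoid a short pattern of base-$p$ digits at every position.

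We rebuild a geometric design over $\mathbb F_q$ so that, outside a small set of points, each block is a union of lines over an extension field $\mathbb F_Q$. The digit argument then bounds the rank. Most of the work goes into keeping the parameters exact and the blocks distinct for arbitrary $n$ and $d$. Our way of reassembling blocks extends the distortion construction of Jungnickel and Tonchev [8, 9].

## 2. Monomials and ranks

Put $e=n-d$. Functions take values in $\overline{\mathbb F}_p$. Let $C(D)$ be the span of the indicator functions of the blocks of $D$, so $\operatorname{rk}D=\dim C(D)$. The corank $\operatorname{cork}D=v-\operatorname{rk}D$ is the dimension of the space of functions that sum to zero on every block.

A function on a product of finite fields of characteristic $p$ has a unique expansion in *reduced* monomials, in which each exponent is less than the size of the corresponding field. Write the exponents in base $p$. *Column $i$* of a monomial consists of the digits of $p^i$ in its exponents. Its *weight* is the sum of all its digits.

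**Lemma 4.** *Let $Q=p^\ell$ and $m\ge2$.*

*(a) The indicator of an affine hyperplane of $\mathbb F_Q^m$ involves only monomials whose column sums are all at most $p-1$. In particular, $\operatorname{rk}AG_1(2,Q)\le\binom{p+1}2^\ell$.*

*(b) The indicator of an affine line of $\mathbb F_Q^m$ involves no monomial in which $m$ consecutive columns consist entirely of the digit $p-1$.*

*(c) On any product of finite fields of characteristic $p$, the indicator of a coset of an additive subgroup of index $p^r$ involves only monomials of weight at most $r(p-1)$.*

Parts (a) and (c) are classical. Part (b) is the digit argument of [4, §3.2] in dual form.

*Proof.* (a) Expand
$$1-(a\cdot y-b)^{Q-1}=1-\prod_{i<\ell}\big((a\cdot y-b)^{p^i}\big)^{p-1}.$$
The $i$th factor contributes only to column $i$.

(b) The indicator is a product of $m-1$ hyperplane indicators, so its total degree is at most $(m-1)(Q-1)$. It equals its own $p$th power, so its set of monomials is closed under cyclic shifts of the columns. If the stated columns occurred, we could shift them to the top. This would give a monomial of degree at least $mQ(1-p^{-m})\ge(m-1)Q$, a contradiction.

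(c) In $\mathbb F_p$-coordinates the indicator has degree at most $r(p-1)$. A monomial of weight $w$ is a product of $w$ $\mathbb F_p$-linear maps, so it has degree at most $w$ in these coordinates. Counting dimensions shows that the monomials of weight at most $w$ span all functions of degree at most $w$. ∎

The next two lemmas estimate the ranks of the geometric designs. These ranks are known exactly [5], but the estimates are easier to use. Define
$$M(n,w)=\#\Big\{a\in\{0,\dots,p-1\}^n:\sum a_i\le w\Big\},\qquad b(n,r)=\sum_{i\le r}\binom ni(q-1)^i .$$

**Lemma 5.** *The space $C(AG_d(n,q))$ contains $\prod_{i<s}P_i^{p^i}$ whenever each $P_i$ is a product of at most $e(p-1)$ $\mathbb F_q$-linear maps $\mathbb F_q^n\to\overline{\mathbb F}_p$. Consequently*
$$\operatorname{rk}PG_d(n,q)\ge\operatorname{rk}AG_d(n,q)\ge M(n,e(p-1))^s .$$

*Proof.* For all $a_{ri}\in\mathbb F_q$, the function
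$$\prod_{r=1}^e\Big(a_{r0}+\sum_i a_{ri}x_i\Big)^{q-1}$$
is constant on the cosets of some $d$-subspace, so it lies in $C(AG_d(n,q))$. It has degree at most $q-1$ in each $a_{ri}$. By interpolation, the coefficient of each monomial in the $a_{ri}$ also lies in this space.

By Lucas's theorem, these coefficients include nonzero multiples of all products of $e$ monomials in $x$ whose column sums are at most $p-1$. Expanding $\prod_i P_i^{p^i}$ gives a linear combination of such products.

In particular, the space contains all $M(n,e(p-1))^s$ reduced monomials whose column sums are at most $e(p-1)$. The projective inequality follows by restricting to an affine chart. ∎

**Lemma 6.** *We have $\operatorname{cork}AG_d(n,q)\le b(n,d(q-1)-1)$ and $\operatorname{cork}PG_d(n,q)\le b(n+1,d(q-1))$.*

*Proof.* Let $\phi=\sum\phi_cx^c$ sum to zero on all affine $d$-flats. Suppose that $\phi_c\neq0$ and that $x^c$ involves at least $d(q-1)$ variables. Any $q-1$ integers have a nonempty subfamily with sum divisible by $q-1$. So there are disjoint sets $S_1,\dots,S_d$ of indices, each of size at most $q-1$, on each of which the sum of the $c_i$ is a positive multiple of $q-1$.

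For $a\in\mathbb F_q^n$, substitute $x_i=a_i\tau_r$ for $i\in S_r$, and $x_i=a_i$ for the other indices. Sum $\phi$ over $\tau\in\mathbb F_q^d$. The sum is zero, because the map $\tau\mapsto x$ either parametrizes a $d$-flat or takes each value a multiple of $q$ times. But the sum is a reduced polynomial in $a$ in which $a^c$ has coefficient $(-1)^d\phi_c$. This contradiction proves the first bound.

In the projective case, regard $\phi$ as a scalar-invariant function on $\mathbb F_q^{n+1}$ vanishing at $0$. It sums to zero on all $(d+1)$-subspaces, and its monomials have degree divisible by $q-1$. If one of them involves more than $d(q-1)$ variables, repeat the argument with an extra set $S_{d+1}$ consisting of all remaining indices. ∎

## 3. Proof of Theorem 1

For $q=4$, Hamada's rank formula [5] reads
$$\operatorname{rk}PG_d(n,4)=1+\sum_{1\le a,b\le n-d}\binom{n+1}{2a-b}\binom{n+1}{2b-a},$$
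with $\operatorname{rk}AG_d(n,4)=\operatorname{rk}PG_d(n,4)-\operatorname{rk}PG_d(n-1,4)$. This gives the values $146$ and $129$, and also $\operatorname{rk}PG_1(3,4)=61$.

**The affine example.** Let $T$ be the union of the two coordinate axes in $\mathbb F_{16}^2$, so $|T|=31$. Order $T$ cyclically so that the first axis is an interval with the origin in its interior. The second axis is then not an interval. Let $\pi$ rotate $T$ by one step and fix all other points.

Take the blocks $\pi^i(L)$, where $L$ is a line of $\mathbb F_{16}^2$ and $0\le i\le20$. This is a union of 21 affine planes, hence a 2-$(256,16,21)$ design. It is simple, for three reasons.

- Every line meets $T$ in a nonempty proper subset. Since 31 is prime, its 21 images are distinct.
- A line other than an axis has at least 14 points outside $T$, and these determine it.
- The images of the two axes lie inside $T$, and only those of the first axis are intervals.

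Every block agrees with a line outside $T$. By Lemma 4(a), the rank is at most $3^4+31=112$. Lemma 5 alone already gives $\operatorname{rk}AG_2(4,4)\ge11^2=121$.

**The projective example.** For any $q$, take as points those of $\mathbb F_{q^2}^2$ together with those of a disjoint copy of $PG(3,q)$, placed "at infinity". List each of the $q^2+1$ parallel classes of the plane $q^2+q+1$ times. Match this list bijectively with the lines of $PG(3,q)$. Extend each affine line in a listed class by the matched line at infinity. The blocks are these sets and the planes of $PG(3,q)$.

The blocks are distinct and have size $q^2+q+1$. Two affine points lie in $q^2+q+1$ blocks. An affine point and a point $x$ at infinity lie in one block for each of the $q^2+q+1$ lines through $x$. Two points at infinity lie in $q^2+(q+1)$ blocks. So the parameters are those of $PG_2(4,q)$.

Modulo $p$, a plane is the sum of its lines through one point. The rank is therefore at most
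$$\operatorname{rk}AG_1(2,q^2)+\operatorname{rk}PG_1(3,q).$$
For $q=4$ this is at most $81+61=142$. ∎

## 4. Rebuilding a geometric design

Let $G$ be $AG_d(n,q)$ or $PG_d(n,q)$. Its underlying vector space $V$ has dimension $n$ or $n+1$ respectively. Write $V=K\oplus U$ with $\dim K=\kappa\le n$.

In the affine case, the points are partitioned into *fibres* $F_z=K+z$, for $z\in U$. In the projective case, choose a representative $z$ of each point of $\mathbb P(U)$. The fibres $F_z=\{\langle y+z\rangle:y\in K\}$ then partition the complement of $\mathbb P(K)$. We identify each fibre with $K$.

For a block $B=x+W$ or $B=\mathbb P(W)$, put $A(B)=W\cap K$. Then $\dim A(B)\ge\kappa-e$, and each nonempty trace $B\cap F_z$ is a coset of $A(B)$.

A *$j$-system* is a map $\psi$ from the affine $j$-flats of $K$ to subsets of $K$ of size $q^j$, with two properties:

1. The cosets of each $j$-subspace are sent to the parts of a partition of $K$.
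2. Any two distinct points lie in $\psi(c)$ for exactly ${\kappa-1\brack j-1}$ flats $c$.

The identity map is a $j$-system.

**Lemma 7.** *Choose a $j$-system $\psi_{z,j}$ for each fibre and each $j$. Form $B^*$ from $B$ by replacing every nonempty trace $c=B\cap F_z$ by $\psi_{z,\dim c}(c)$. In the projective case, leave $B\cap\mathbb P(K)$ unchanged. Then the sets $B^*$ form a design with the parameters of $G$.*

*Proof.* Block sizes are unchanged. Let $\Gamma$ be the group of maps $(y,z)\mapsto(y+\alpha(z),z)$, where $\alpha:U\to K$ is affine in the affine case and linear in the projective case. This group preserves $G$ and $A(B)$. It induces every pair of translations on any two distinct fibres.

Take two points in distinct fibres, and fix a subspace $A$. Among the blocks with $A(B)=A$ that meet both fibres, every pair of cosets of $A$ occurs equally often as the pair of traces, by the action of $\Gamma$. By property 1, exactly one pair of cosets covers the two points, both before and after the replacement. So their count is unchanged. The same argument applies when one point lies in $\mathbb P(K)$, since $B\cap\mathbb P(K)=\mathbb P(A)$. Pairs inside $\mathbb P(K)$ are unaffected.

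Finally, take two points in one fibre $F_z$. By the actions of $\Gamma$ and $GL(K)$, the number of blocks with trace $c$ on $F_z$ depends only on $\dim c$. Property 2 shows that their count is unchanged. ∎

### Systems from a single subspace

Identify $K$ with $\mathbb F_{q^\kappa}$. Let $0<j<\kappa$ and $g=\gcd(\kappa,j)$. A *seed* is an $\mathbb F_{q^g}$-subspace $A_j\subset K$ of dimension $j$ over $\mathbb F_q$.

The set $\{\gamma:\gamma A_j\subseteq A_j\}$ is a subfield whose degree over $\mathbb F_q$ divides both $\kappa$ and $j$. It is therefore $\mathbb F_{q^g}$. So $A_j$ has exactly $(q^\kappa-1)/(q^g-1)$ distinct *multiples* $\gamma A_j$, with $\gamma\ne0$. Since $K^*$ is transitive on nonzero vectors, the cosets of these multiples form a simple design $D_j$ of index $\lambda_j=(q^j-1)/(q^g-1)$.

We have
$${\kappa\brack j}(q^j-1)={\kappa-1\brack j-1}(q^\kappa-1),\qquad \gcd(q^j-1,q^\kappa-1)=q^g-1 .$$
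Hence $\mu={\kappa-1\brack j-1}/\lambda_j$ is an integer, and there is a bijection $A\mapsto(A',i_A)$ from the $j$-subspaces of $K$ to
$$\{\text{multiples of }A_j\}\times\{1,\dots,\mu\}.$$
Choose $\sigma_A\in GL(K)$ with $\sigma_AA=A'$. For any permutations $\pi_1,\dots,\pi_\mu$ of $K$, the formula
$$\psi(c)=\pi_{i_A}(\sigma_Ac)\qquad(c\text{ a coset of }A)\tag{1}$$
defines a $j$-system, since its values form $\mu$ permuted copies of $D_j$. When all the $\pi_i$ are the identity, we call it the *linear system* of the seed.

**Lemma 8.** *Suppose $f=\kappa-j\ge2$. There are a set $T_f\subseteq K$ with $|T_f|\le90\kappa q^f\ln q$ and an injective $j$-system whose values agree with those of the linear system outside $T_f$.*

*Proof.* Put $\nu=60\kappa\ln q$. If $q^j\le\nu$, take $T_f=K$ and the identity system.

Otherwise, put each point in $T_f$ independently with probability $\nu/q^j$. The design $D_j$ has at most $q^{2\kappa}$ blocks, and $2q^{2\kappa}\exp(-\nu/12)<1$. By Chernoff's bound, we can choose $T_f$ so that every block of $D_j$ meets it in between $\nu/2$ and $3\nu/2$ points.

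Summing over a parallel class gives $|T_f|\le3\nu q^f/2$. It also gives, for each block $c$ of $D_j$,
$$\frac{|T_f|}{|c\cap T_f|}\ge1+\frac{q^f-1}3\ge q^{f/2},$$
where we used $q^f\ge4$. Therefore
$$\binom{|T_f|}{|c\cap T_f|}\ge q^{f\nu/4}>q^{2(\kappa+1)f}.$$

In (1), take independent uniform permutations of $T_f$, extended by the identity. Blocks in one copy of $D_j$ are distinct. Two blocks in different copies coincide with probability less than $q^{-2(\kappa+1)f}$. There are at most $q^{(\kappa+1)f}$ flats of dimension $j$, so a union bound finishes the proof. ∎

Now suppose $2\le e<\kappa\le n$, and choose seeds $A_j$ for $\kappa-e\le j\le\kappa-2$. Call a block $B$ of $G$ *admissible* if $A(B)$ is a multiple of a seed or has codimension at most one in $K$. Let $C'\subseteq C(G)$ be the span of the admissible blocks.

**Proposition 9.** *Some simple design $D$ with the parameters of $G$ satisfies $\operatorname{rk}D\le\dim C'+E$, where*
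$$E=q^\kappa\ \text{ if $G$ is projective},\qquad E=O_q\big(\kappa eq^e(1+(e-2)n)\big)\ \text{ if $G$ is affine}.$$

*Proof.* Apply Lemma 7, using on every fibre the linear systems for $\kappa-e\le j\le\kappa-2$ and the identity for other $j$. On the fibres, $B^*$ agrees with an admissible block, namely $B$ or $(\sigma_{A(B)}\oplus1)B$. By property 1, $B$ is determined by $B^*$ together with $A(B)$.

In the projective case, $B^*\cap\mathbb P(K)$ determines $A(B)$, so the design is simple. Each block agrees with an admissible block outside $\mathbb P(K)$, which has fewer than $q^\kappa$ points.

In the affine case we modify the construction. For $2\le f\le e$, choose $Z_f\subseteq U$ meeting every flat of codimension $e-f$ in $U$. There are at most $q^{(n+1)(e-f)}$ such flats, so choosing points at random gives such a set with
$$|Z_f|\le1+(n+1)(e-f)q^{e-f}\ln q.$$
For $z\in Z_f$, take $\psi_{z,\kappa-f}$ to be the injective system of Lemma 8.

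The sizes of the traces of $B^*$ determine the codimension $f$ of $A(B)$ in $K$. If $f\le1$, then $B^*=B$. Otherwise $B$ projects onto a flat of codimension $e-f$ in $U$, so it meets a fibre indexed by $Z_f$. The trace of $B^*$ on that fibre determines $A(B)$. Thus the design is simple.

Every block agrees with an admissible block outside $\bigcup_fT_f\times Z_f$. This set has at most $\sum_f|T_f||Z_f|$ points, which gives the stated $E$. ∎

In the next two sections $\kappa=mt$ and $Q=q^t$, so that $K\cong\mathbb F_Q^m$. We use two facts. Multiplication by an element of $K$ is $\mathbb F_Q$-linear. Also, every $\mathbb F_q$-hyperplane $\{\operatorname{Tr}(a\cdot y)=0\}$ of $K$ contains the $\mathbb F_Q$-hyperplane $\{a\cdot y=0\}$.

## 5. Proof of Theorem 3

Constants in this section depend only on $q$ and $\varepsilon$, and $n$ is large. Put $R=M(n,e(p-1))^s$. By Lemma 5, $R\le\operatorname{rk}G$. It suffices to make both terms in Proposition 9 at most $R\exp(-\Omega(n))$.

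**The choice of $K$.** Let $r=\min(d,e)$. Among $n$ coordinates, choose $r$ disjoint pairs and $e-r$ further single coordinates. Allowing digit sum at most $p-1$ on each, and zero elsewhere, gives $M(n,e(p-1))\ge p^e((p+1)/2)^r$. Hence
$$R\ge q^e(3/2)^{\varepsilon n}.$$

Fix $0<\beta\le\varepsilon$ with $q^\beta\le(5/4)^\varepsilon$. Let $h$ be the power of two with $\beta n/4<h\le\beta n/2$. Put $a=\lceil e/h\rceil+1$ and $\kappa=ah$. Then
$$e+h\le\kappa\le e+\beta n\le n,\qquad a\le4/\beta.$$
In both geometries it follows that
$$E=O(n^4q^{e+\beta n})\le R\exp(-\Omega(n)).$$

Let $t$ be the largest power of two not exceeding $h/a$. Then $t\mid\kappa$ and $t\ge\beta^2n/32$. Thus $m=\kappa/t$ satisfies $2\le m\le32/\beta^2$. Put $Q=q^t$.

**The seeds.** Let $\kappa-e\le j\le\kappa-2$, so that $j\ge h$. Put $g=\gcd(\kappa,j)$ and $g'=\operatorname{lcm}(g,t)$. Then $g'\mid\kappa$, and we claim that $g'\le j$. If $t\mid g$, then $g'=g\le j$. Otherwise $g'$ is $t$ times the odd part of $g$. That odd part divides $a$, so $g'\le ta\le h\le j$.

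We may therefore choose the seed $A_j$ to contain the subfield $\mathbb F_{q^{g'}}$, and hence $\mathbb F_Q$. Every admissible block now meets each fibre in a disjoint union of $\mathbb F_Q$-lines.

**Counting monomials.** Write $V=\mathbb F_Q^m\times\mathbb F_q^{N-\kappa}$, where $N\in\{n,n+1\}$. In the projective case, represent a block $\mathbb P(W)$ by the indicator of $W$ on $V$. This cannot decrease the dimension of the span.

A monomial on $V$ is a string of $sN$ digits. Among the digits of the $\mathbb F_Q$-variables, mark $\lfloor st/m\rfloor=\Omega(n)$ disjoint windows of $m$ consecutive columns. Each window has $m^2$ digits. By Lemma 4(b) and (c), a monomial occurring in an admissible block has weight at most $se(p-1)$, and none of its windows consists entirely of the digit $p-1$.

For $0<\theta\le1$, put $\zeta=1+\theta+\dots+\theta^{p-1}$. Summing $\theta^{\text{weight}-se(p-1)}$ over all strings that satisfy the window condition gives
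$$\dim C'\le\theta^{-se(p-1)}\zeta^{sN}\Big(1-(\theta^{p-1}/\zeta)^{m^2}\Big)^{\lfloor st/m\rfloor}.\tag{2}$$

Choose $\theta$ so that the distribution $\Pr(i)=\theta^i/\zeta$ on $\{0,\dots,p-1\}$ has mean $(p-1)\min(e/n,1/2)$. Then $\theta$ is bounded away from zero. So the last factor in (2) is $\exp(-\Omega(n))$.

Let $X$ be the sum of $n$ independent digits with this distribution. By the Berry–Esseen theorem, $\mathbb EX-\sqrt n\le X\le\mathbb EX$ with probability $\Omega(1)$. Either $\mathbb EX=e(p-1)$, or $\theta=1$ and $\mathbb EX\le e(p-1)$. In both cases, each string in this event is counted by $M(n,e(p-1))$ and has probability at most $\theta^{e(p-1)-\sqrt n}\zeta^{-n}$. Hence
$$\theta^{-e(p-1)}\zeta^n\le M(n,e(p-1))\exp(O(\sqrt n)).$$
Substituting in (2) gives $\dim C'\le R\exp(-\Omega(n))$. Since $v\le q^{n+1}$, the theorem follows. ∎

## 6. Small codimension

**Proposition 10.** *There is a $\delta=\delta(q)>0$ such that the conclusion of Theorem 2 holds for large $n$ whenever $2\le e\le\delta n$ and $G\ne PG_{n-2}(n,2)$.*

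*Proof.* Let $m\ge2$ be a power of two, to be chosen in terms of $q$. Let $t$ be the power of two with $e\le t<2e$. Put $\kappa=mt$ and $Q=q^t$. Taking $\delta\le1/(4m)$ ensures that $\kappa\le n/2$.

For $\kappa-e\le j\le\kappa-2$, the number $\gcd(\kappa,j)$ is a power of two not exceeding $e$, so it divides $t$. Also $j\ge\kappa-t$. We may therefore choose each seed to contain an $\mathbb F_Q$-hyperplane of $K$. Every admissible block then meets each fibre in a disjoint union of affine $\mathbb F_Q$-hyperplanes.

Put $S=\operatorname{rk}G-\dim C'$. By Proposition 9, it suffices to show that $S>E$.

In the affine case, use coordinates $y_1,\dots,y_m\in\mathbb F_Q$ on $K$ and $z_1,\dots,z_{n-\kappa}\in\mathbb F_q$ on $U$. Consider the monomials
$$y_a^{p-1}y_b\,z_{i_1}\cdots z_{i_{e-2}},\qquad a<b,\quad i_1<\dots<i_{e-2}.$$
Each is a product of $p+e-2\le e(p-1)$ $\mathbb F_q$-linear maps, so it lies in $C(G)$ by Lemma 5. Its $y$-part has a column with sum $p$, so by Lemma 4(a) it occurs in no element of $C'$. Thus
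$$S\ge\binom m2\binom{n-\kappa}{e-2}.\tag{3}$$

If $e=2$ and $q>2$, we also have $S\ge n-\kappa$. To see this, apply the same argument to $y_1^{p-1}y_2z_i$ when $p$ is odd, and to $y_1y_2z_i^2$ when $p=2$.

These bounds hold in the projective case too. Restrict to an affine chart whose hyperplane at infinity contains $\mathbb P(K)$. This maps $C(G)$ onto the affine code, and it sends admissible blocks to admissible blocks or to zero.

It remains to compare $S$ with $E$.

- *Affine, $e\in\{2,3\}$.* Here $E=O_q(mn^{e-2})$, while $S\ge\binom m2(n/2)^{e-2}$. Fix $m$ large enough that $S>E$.
- *Projective, with $e=3$, or with $e=2$ and $q>2$.* Here $E=O_q(1)$ and $S\ge n/2$.
- *Either geometry, $e\ge4$.* Here $E\le nc^e$ for some $c=c(q)$. By (3),
$$S\ge\Big(\frac n{2e}\Big)^{e-2}\ge\frac n{2e}(2\delta)^{-e/4}.$$
This exceeds $nc^e$ if $\delta$ is small enough. ∎

## 7. Small dimension

In this range we compare coranks, and we remove repeated blocks in a different way.

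**Lemma 11.** *Let $2\le d<n'\le n/2$. Let $D_0$ be a design, possibly with repeated blocks, with the parameters of $AG_d(n',q)$. Then some simple design with the parameters of $AG_d(n,q)$ has corank at least $\operatorname{cork}D_0$. The same holds with $PG$ in place of $AG$.*

*Proof.* Use the fibres of Section 4 with $\dim K=n-n'$. They are indexed by the points of the geometric design $G_0$ of dimension $n'$ on $U$ or $\mathbb P(U)$. Identify these points with those of $D_0$. Let $k$ be the block size and $\lambda_0$ the index of $G_0$.

The blocks $B$ with $A(B)=0$ are the graphs of affine maps (linear maps, in the projective case) from blocks of $G_0$ to $K$. For one fixed, ordered block of $G_0$, these maps form a subgroup $\Phi\le K^k$ of order $|K|^{d+1}$. Any two coordinates take each pair of values exactly $|K|^{d-1}$ times on $\Phi$, and hence on every coset of $\Phi$. So the blocks with $A(B)=0$ cover each pair of points in distinct fibres $\lambda_0|K|^{d-1}$ times, and they cover no other pair.

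Delete these blocks. For each block of $D_0$, order its points and insert the graphs of all maps in one coset of $\Phi$. All pair counts are restored. For repeated copies of a block, use the same ordering and different cosets. There are enough cosets, because $k\ge2^d\ge2d$ and so the multiplicity of a block is at most
$$\lambda_0\le q^{n'(d-1)}\le|K|^{k-d-1}.$$

The new blocks are distinct and meet some fibres in exactly one point. The retained blocks meet every fibre in a multiple of $q$ points. So the design is simple.

Let $\phi$ sum to zero on all blocks of $D_0$. Give every point of $F_z$ the value $\phi(z)$, and in the projective case give $\mathbb P(K)$ the value zero. This function sums to zero on both the new and the retained blocks. ∎

**Proposition 12.** *There is a $\delta=\delta(q)>0$ such that the conclusion of Theorem 2 holds for large $n$ whenever $2\le d\le\delta n$.*

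*Proof.* Assume $\delta\le1/4$. Put $Q=q^d$, $m=\lfloor n/(2d)\rfloor\ge2$ and $n'=md$.

In the affine case, let $D_0$ consist of ${n'-1\brack d-1}$ copies of $AG_1(m,Q)$. In the projective case, apply Lemma 7 to $PG_d(n',q)$ with $\kappa=n'$, using the linear $d$-system with seed $\mathbb F_Q$. There is a single fibre $\mathbb F_Q^m$, and each block of the resulting design $D_0$ meets it in an $\mathbb F_Q$-line or not at all.

Polynomials on $\mathbb F_Q^m$ of degree at most $Q-2$ sum to zero on every line. Extend them by zero in the projective case. Lemma 11 gives a simple design $D$ with the parameters of $G$ and
$$\operatorname{cork}D\ge\binom{m+Q-2}{m}.\tag{4}$$

We compare (4) with Lemma 6. Fix $d_0$ so that $q^d-2>6qd$ for all $d>d_0$.

*Case 1: $d\le d_0$.* The bound (4) is $\Omega_q(n^{q^d-2})$. The geometric corank is $O_q(n^{d(q-1)-1})$ in the affine case and $O_q(n^{d(q-1)})$ in the projective case. We have $q^d-2\ge d(q-1)$, with equality only for $q=d=2$. This settles everything except $PG_2(n,2)$, which is treated below.

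*Case 2: $d>d_0$ and $Q\le n^2$.* For large $n$, we have $m\ge n^{2/3}$, and $w=\min(Q-2,\lfloor n^{1/3}\rfloor)$ exceeds $6qd$. The bound (4) is at least
$$(m/w)^w\ge n^{w/3}>n^{2qd}\ge b(n+1,d(q-1)).$$

*Case 3: $Q>n^2$.* The bound (4) is at least $(Q/m)^m\ge Q^{m/2}\ge q^{n/8}$. Let $H$ be the binary entropy function. For small $\delta$ and large $n$,
$$b(n+1,d(q-1))\le q^{q\delta n}\,2^{(n+1)H(q\delta)}<q^{n/8}.$$

*The case $PG_2(n,2)$.* We use a different $D_0$. Let $m$ now be the largest even integer with $n'=3m-1\le n/2$, and take the point set $\mathbb F_8^m\setminus\{0\}$. For $\mathbb F_8$-independent $x,y$, put
$$B(x,y)=\{ax+a^{-1}y:a\in\mathbb F_8^*\}.$$
The maps $(x,y)\mapsto(bx,b^{-1}y)$ and $(x,y)\mapsto(y,x)$ generate a group of order 14. It acts freely on ordered independent pairs and preserves $B(x,y)$. Take one block $B(x,y)$ for each orbit.

Any two points of such a block are independent, since $a/b\ne b/a$ for distinct $a,b\in\mathbb F_8^*$. By the transitivity of $GL(m,8)$, each independent pair is covered $42/14=3$ times. Adding three copies of each set $\mathbb F_8^*x$ gives a 2-$(8^m-1,7,3)$ design. The index $2^{3m-2}-1$ of $PG_2(n',2)$ is divisible by 3. So repeating this design gives a design $D_0$ with the parameters of $PG_2(n',2)$.

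Every cubic form sums to zero on every block, because $\sum_{a\in\mathbb F_8^*}a^i=0$ for $i=\pm1,\pm3$. Lemma 11 gives a simple design of corank at least $\binom m3=\Omega(n^3)$. By Lemma 6, $\operatorname{cork}PG_2(n,2)=O(n^2)$. ∎

**Proof of Theorem 2.** Let $\delta$ be small enough for Propositions 10 and 12. They cover $e\le\delta n$ and $d\le\delta n$. Theorem 3 with $\varepsilon=\delta$ covers the remaining values of $d$. ∎

## 8. What remains open

The range $2\le d\le n-2$ cannot be enlarged in general, since the conjecture is true for $PG_1(n,2)$, $AG_1(n,3)$ and the binary hyperplane designs. Our constructions do not decide the other cases with $d\in\{1,n-1\}$, which include projective planes, or the family $PG_{n-2}(n,2)$.

The binary affine geometric designs with $d\ge2$ are also 3-designs. We match their parameters as 2-designs, and make no claim about the minimum rank among 3-designs.
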